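\documentclass[a4paper,12pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage[breaklinks]{hyperref}
\setlist[enumerate,1]{(a)}
\setlist{nosep}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
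\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\pD}{{}^{p}\!D}
\numberwithin{equation}{section}

\begin{document}
\title{Local acyclicity and perversity of Igusa sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Igusa sheaves of a Shimura variety of abelian type are
universally locally acyclic, as conjectured by Daniels, van Hoften, Kim, and
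Zhang, and that they are semiperverse. There is no restriction on the
prime~$p$. Both properties are checked on the flag variety, and the argument
applies to every Shimura datum admitting an Igusa stack. The geometric input
is an Artin vanishing theorem for the Hodge-Tate period map, which we prove
for all Shimura varieties. In the abelian type case, we also show that
passing to the good reduction locus does not change the Igusa sheaves.
\end{abstract}

\section*{Introduction}
Igusa stacks were conjectured by Scholze and first constructed by Zhang
\cite{Zhang}, for Shimura varieties of PEL type. They are now available for
Hodge type \cite{DHKZ1,Kim} and for abelian type \cite{DHKZ2}. They express
the cohomology of a Shimura variety through a Hecke operator applied to a
sheaf on the stack $\Bun_G$ of Fargues and Scholze \cite{FS}, the
\emph{Igusa sheaf}. Finiteness and vanishing theorems for this cohomology can
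then be deduced from properties of that sheaf (see for example \cite{HL}).

Daniels, van Hoften, Kim, and Zhang conjectured that Igusa sheaves are
universally locally acyclic, and they left their perversity as a conjecture
as well \cite[Conjecture 5.2.4 and Section 1.4]{DHKZ2}. We establish both
properties.

\begin{theorem}\label{t.main}
Let $(\sG,\sX)$ be a Shimura datum of abelian type, let $\ell\neq p$ be
primes, and let $\Lambda$ be a commutative $\Z/\ell^n\Z$-algebra. Let
$f\colon \Igs\to \Bun_{G,\mu^{-1}}$ be the Igusa stack over $\bar\F_p$ of
sufficiently small level $K^p$, and let $f^\circ$ be the restriction of $f$ to
the good reduction locus. Let $W$ be a standard $\Lambda$-local system on
$\Igs$.
\begin{enumerate}
\item The complexes $f_!W$, $f_*W$, $f^\circ_!W$, $f^\circ_*W$ are
    universally locally acyclic over $\bar\F_p$.
\item We have $f_!W\in \pD^{\le 0}$ and $f_*W\in \pD^{\ge 0}$. If the Shimura
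    variety is proper, then $f_*W$ is perverse.
\item The natural maps $f^\circ_!W\to f_!W$ and $f_*W\to f^\circ_*W$ are
    isomorphisms. Thus (b) holds for $f^\circ$ as well.
\end{enumerate}
\end{theorem}

In this statement $G=\sG_{\Q_p}$, $\mu$ is the Hodge cocharacter, and
$(\pD^{\le 0},\pD^{\ge 0})$ is the perverse $t$-structure recalled in
Subsection \ref{ss.BL}. Standard local systems come from the finite covers in
the tower of Shimura varieties (Definition \ref{d.igs}).

\begin{remark}
For proper Shimura varieties, (c) is vacuous and (a) follows from the
cohomological smoothness of $\Igs$, but (b) still requires an argument.
Part~(b) goes back to Caraiani and Scholze \cite{CS1,CS2}, who proved
statements of this kind for nearby cycles on the flag variety in PEL cases.
On $\Bun_G$, it was obtained by Hamann and Lee \cite{HL} for certain
unramified PEL data and in \cite{DHKZ1} for proper Shimura varieties of Hodge
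type. These results rest on the affineness of Igusa varieties or of their
partial minimal compactifications. Yang and Zhu \cite{YZ} study a schematic
counterpart of the Igusa sheaf and prove torsion vanishing for most Shimura
varieties of abelian type. Caraiani, Hamann, and Zhang \cite{CHZ} study local
acyclicity in their work on the intersection cohomology of Igusa stacks.
Part (c) refines the comparison by Lan and Stroh \cite{LS} between the
cohomology of a Shimura variety and that of its nearby cycles.
\end{remark}

The usual route to (a) and (b) is to compactify $f$ and to identify its
fibers by means of integral models. We pull back to the flag variety $\Fl$
first. There $f$ becomes the Hodge-Tate period map $\pi$, which extends to a
toroidal compactification in characteristic zero. The two facts needed about
$\pi$ hold for every Shimura datum, including the exceptional ones.

\begin{theorem}\label{t.HT}
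Let $\pi\colon S_\infty\to \Fl$ be the Hodge-Tate period map of an arbitrary
Shimura variety of dimension $d$, with infinite level at $p$. Let $W$ be the
pullback of an algebraic $\Lambda$-local system at finite level.
\begin{enumerate}
\item For every quasi-compact open $V\subseteq \Fl$ and every sufficiently
    small compact open subgroup $K\subseteq G(\Q_p)$, the complex
    $R\Gamma(V,\pi_!W)^K$ is perfect.
\item The topology of $\Fl$ has a basis of quasi-compact opens $V$ such that
    $H^i(V',\pi_!W)=0$ for all $i>d$ and all finite \'etale $V'\to V$.
\end{enumerate}
\end{theorem}

To return to $\Bun_G$, we note that the quasi-compact opens of $\Fl$ provide
compact generators for the category of sheaves on $\Bun_{G,\mu^{-1}}$. Hence
(a) implies the local acyclicity of $f_!W$. We then show that each Newton
stratum of $\Fl$ contains a point whose residue field has large cohomological
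dimension. At such a point, (b) forces the required bound on the stalk of
$f_!W$. This step is modeled on the converse to Artin's theorem in
\cite[4.1.6]{BBD}. The assertions on $f_*W$ follow by Verdier duality, which
preserves local acyclicity because the latter is a form of dualizability
\cite{LZ,FS}.

Section \ref{s.1} contains the two criteria for sheaves on $\Bun_G$ and is
purely local. Theorem \ref{t.HT} is proved in Section \ref{s.2}. In Section
\ref{s.3}, we deduce Theorem \ref{t.main} and give consequences for the
fibers of~$\pi$.

\section{Sheaves on $\Bun_G$ and the flag variety}\label{s.1}
After some recollections in Subsection \ref{ss.BL}, we show that local
acyclicity (Subsection \ref{ss.ula}) and semiperversity (Subsection
\ref{ss.perv}) can be read off from cohomology groups on the flag variety.

Throughout the paper, $\ell\neq p$ are primes and $\Lambda$ is a commutative
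$\Z/\ell^n\Z$-algebra. We put $C=\mathbb{C}_p$ and $k=\bar\F_p$. We write
$D(-)$ for the category $D_{\text{\'et}}(-,\Lambda)$ of \cite{ECD}. All
functors on sheaves are derived. We identify rigid spaces with their
diamonds, and $\cH(x)$ is the completed residue field of a point $x$. We use
freely that finite \'etale covers and cohomology are compatible with
cofiltered limits of spatial diamonds \cite[Propositions 11.23, 14.9]{ECD}.

\subsection{The Beauville-Laszlo map}\label{ss.BL}
Let $G$ be a reductive group over $\Q_p$ and let $\mu$ be a conjugacy class
of minuscule cocharacters. The Schubert cell
$\Fl=\mathrm{Gr}_{G,\mu^{-1},C}$ is a flag variety over $C$ of dimension
$d=\langle 2\rho,\mu\rangle$. The image of the Beauville-Laszlo map
$\BL\colon \Fl\to \Bun_{G,k}$ is an open substack $\cB=\Bun_{G,\mu^{-1}}$ with
finitely many points. For $b\in|\cB|$, let $\cE_b$ be the corresponding
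$G$-bundle, $i_b\colon \cB^b\to \cB$ the stratum, $\nu_b$ the Newton point,
and $d_b=\langle 2\rho,\nu_b\rangle$. We need the following results.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} For $K\subseteq G(\Q_p)$ compact open, the map $[\Fl/K]\to
    \cB\times \Spd C$ is separated, representable in locally spatial
    diamonds, and cohomologically smooth. Pullback $D(\cB)\to D(\cB\times
    \Spd C)$ is an equivalence \cite[Theorem IV.1.19 and its proof,
    Corollary V.2.3]{FS}.
\item\label{B2} The stratum $\cB^b$ is the classifying stack of $\tilde
    G_b=\mathrm{Aut}(\cE_b)$. This group is an extension of $G_b(\Q_p)$ by a
    successive extension of the Banach-Colmez spaces of the positive
    Harder-Narasimhan pieces of $\mathrm{ad}\,\cE_b$. The stack $\cB^b$ is
    cohomologically smooth of dimension $-d_b$. Pullback along $\cB^b\to
    [*/G_b(\Q_p)]$ identifies $D(\cB^b)$ with the derived category of smooth
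    representations of $G_b(\Q_p)$ \cite[III.5, IV.1.22, V.2.2]{FS}. We
    write $A_b$ for the complex corresponding to $i_b^*A$.
\item\label{B3} For $H\subseteq G_b(\Q_p)$ open and pro-$p$, the functor
    $A\mapsto A_b^H$ on $D(\cB)$ is corepresentable. If $A_b^H$ is perfect
    for all $b$ and $H$, then $A$ is universally locally acyclic over $k$.
    These are \cite[Theorems V.4.1, V.7.1]{FS}, applied respectively to the
    $*$-extension and the $!$-extension of $A$ to $\Bun_G$.
\item\label{B4} Verdier duality $\mathbb{D}$ preserves universal local
    acyclicity. For schemes, Lu and Zheng deduced this from the equivalence
    with dualizability \cite[Theorem 2.16, Corollary 2.18]{LZ}. We use the
    version for diamonds and Artin v-stacks \cite[IV.2.3, IV.2.4]{FS}.
\end{enumerate}
By definition, $A\in \pD^{\le 0}$ if $i_b^*A\in D^{\le d_b}$ for all $b$, and
$A\in \pD^{\ge 0}$ if $i_b^!A\in D^{\ge d_b}$ for all $b$. We have
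$i_b^!\mathbb{D}A=R\mathcal{H}om(i_b^*A,\omega_b)$, where the dualizing
complex $\omega_b$ of $\cB^b$ is concentrated in degree $2d_b$ by \ref{B2}.
Therefore
\begin{equation}\label{e.dual}
\mathbb{D}(\pD^{\le 0})\subseteq \pD^{\ge 0}.
\end{equation}

\begin{construction}\label{c.M}
For $b\in |\cB|$, let $M_b$ be the fiber of $\BL$ over $\cE_b\colon \Spd k\to
\cB$. This is the local Shimura variety at infinite level over $C$, a
nonempty locally spatial diamond. It has two period maps
\[\Fl\xleftarrow{\ \pi_1\ } M_b\xrightarrow{\ \pi_2\ }\Fl'.\]
The map $\pi_1$ is a $\tilde G_b$-torsor over $\Fl^b=\BL^{-1}(\cB^b)$. The map
$\pi_2$ is a $G(\Q_p)$-torsor over an open subset of a flag variety $\Fl'$ of
dimension $d$ \cite[Lectures 23, 24]{SW}. This open subset is nonempty, so it
has a $C$-point, which lifts to $M_b$. In particular, $\Fl^b(C)\neq
\emptyset$.
\end{construction}

\subsection{A criterion for local acyclicity}\label{ss.ula}
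A quasi-compact open $V\subseteq \Fl$ has open stabilizer in $G(\Q_p)$. Let
$K$ be an open pro-$p$ subgroup of the stabilizer. For $A\in D(\cB)$, the
complex $R\Gamma(V,\BL^*A)$ is a complex of smooth representations of $K$,
and its $K$-invariants compute the cohomology of $A$ on $[V/K]$.

\begin{prop}\label{p.ula}
Let $K_0\subseteq G(\Q_p)$ be an open pro-$p$ subgroup and let $A\in D(\cB)$.
Assume that $R\Gamma(V,\BL^*A)^K$ is perfect for every quasi-compact open
$V\subseteq \Fl$ and every open subgroup $K\subseteq K_0$ stabilizing $V$.
Then $A_b^H$ is perfect for all $b\in|\cB|$ and all open pro-$p$ subgroups
$H\subseteq G_b(\Q_p)$. In particular, $A$ is universally locally acyclic.
\end{prop}

\begin{proof}
For each pair $(V,K)$, the map $v\colon [V/K]\to \cB\times \Spd C$ is
cohomologically smooth by \ref{B1}. Thus $v^*$ has the left adjoint
$v_!(-\otimes v^!\Lambda)$, and the object $P_{V,K}=v_!v^!\Lambda$ of $D(\cB)$
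satisfies
\[R\mathrm{Hom}(P_{V,K},A')=R\Gamma(V,\BL^*A')^K\qquad (A'\in D(\cB)).\]
Since $V$ is spatial of finite cohomological dimension and $K$ is pro-$p$,
this functor commutes with direct sums. So $P_{V,K}$ is compact.

We claim that the objects $P_{V,K}$ generate $D(\cB)$. Let $A'$ be right
orthogonal to all of them. Taking the colimit over $K$ gives
$R\Gamma(V,\BL^*A')=0$ for every $V$. For $b\in|\cB|$, choose $x\in \Fl^b(C)$
(Construction \ref{c.M}). Open neighborhoods of $x$ are cofinal among its
\'etale neighborhoods, so the colimit over $V\ni x$ gives $A'_b=0$. Hence
$A'=0$.

It follows that every compact object lies in the thick subcategory generated
by the $P_{V,K}$ \cite[Lemma 2.2]{Neeman}. By the assumption,
$R\mathrm{Hom}(P,A)$ is then perfect for every compact $P$. The functor
$A'\mapsto (A'_b)^H$ commutes with direct sums, so the object corepresenting
it is compact. We conclude by \ref{B3}.
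\end{proof}

\subsection{A criterion for semiperversity}\label{ss.perv}
The next lemma is a Galois-theoretic analogue of the formula for the
dimension of $\Fl^b$ in \cite[Section 4.2]{CS1}, which is also obtained by
comparing the two period maps. The dimension formula would not suffice here,
because the residue field of $\cH(x)$ need not be finitely generated over
$k$.

\begin{lemma}\label{l.cd}
For every $b\in|\cB|$, there is a point $x\in \Fl^b$ of rank one with
\[d-d_b\le \cd_\ell\, \cH(x)\le d.\]
\end{lemma}

\begin{proof}
A maximal point $y$ of a locally spatial diamond has the form $\Spd
C(y)/\Gamma_y$, with $C(y)$ algebraically closed and $\Gamma_y$ a profinite
group acting faithfully. On a rigid space, $\Gamma_y$ is the absolute Galois
group of $\cH(y)$. For a diamond over an algebraically closed field,
$\cd_\ell\,\Gamma_y$ is at most its geometric transcendence dimension
$\mathrm{dim.trg}$ \cite[Propositions 21.9, 21.16]{ECD}. This gives the upper
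bound for any $x$.

Let $z$ be the Gauss point of a small closed polydisc in the image of
$\pi_2$. The field $\cH(z)$ has divisible value group and residue field
$k(T_1,\dots,T_d)$, so $\cd_\ell\,\Gamma_z=d$. Let $y\in M_b$ be a point
above $z$. Then $\Gamma_y$ is the kernel of the homomorphism $\Gamma_z\to
G(\Q_p)$ classifying the torsor $\pi_2$. The image is compact, so it has an
open pro-$p$ subgroup. By \cite[I.3.3, Proposition 14]{Serre}, we get
$\cd_\ell\,\Gamma_y=d$.

Put $x=\pi_1(y)$. The pullback to $y$ of the $\Gamma_x$-torsor $\Spd C(x)\to
x$ defines a homomorphism $\Gamma_y\to \Gamma_x$. Its kernel is $\Gamma_{y'}$
for a maximal point $y'$ of the geometric fiber of $\pi_1$ at $x$. This fiber
is isomorphic to $\tilde G_b\times \Spd C(x)$. Since $\mu$ is minuscule and
$b\in|\cB|$, we have $|\langle \alpha,\nu_b\rangle|\le 1$ for every root
$\alpha$. The positive part of $\mathrm{ad}\,\cE_b$ is thus a sum of bundles
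$\cO(r/s)$ with $0<r/s\le 1$, whose degrees $r$ add up to $d_b$. The
Banach-Colmez space of such a bundle is a perfectoid open polydisc of
dimension $r$ \cite[Proposition II.2.5]{FS}. By \ref{B2} and the
subadditivity of $\mathrm{dim.trg}$, the fiber has $\mathrm{dim.trg}\le d_b$.
Consequently,
\[d=\cd_\ell\,\Gamma_y\le \cd_\ell\,\Gamma_{y'}+\cd_\ell\,\Gamma_x\le
d_b+\cd_\ell\,\Gamma_x.\qedhere\]
\end{proof}

\begin{prop}\label{p.perv}
Let $A\in D(\cB)$ be bounded. Assume that $\Fl$ has a basis of quasi-compact
opens $V$ such that $H^i(V',\BL^*A)=0$ for all $i>d$ and all finite \'etale
$V'\to V$. Then $A\in \pD^{\le 0}$.
\end{prop}

\begin{proof}
Let $b$ be such that $A_b\neq 0$, and let $m$ be the largest integer with
$N=H^m(A_b)\neq 0$. Take $x$ as in Lemma \ref{l.cd} and put
$e=\cd_\ell\,\Gamma_x$. The stalk $A_x$ of $\BL^*A$ is a complex of discrete
$\Gamma_x$-modules with underlying complex $A_b$. As $x$ has rank one, $\Spd
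\cH(x)$ is the limit of the members $V\ni x$ of the basis. Every finite
extension of $\cH(x)$ comes from a finite \'etale cover of some $V$. Passing
to the limit, we obtain $H^i(\Gamma,A_x)=0$ for all $i>d$ and all open
subgroups $\Gamma\subseteq \Gamma_x$. A second passage to the limit gives the
same for all closed subgroups.

By \ref{B2}, $\Gamma_x$ acts on $N$ through a continuous homomorphism to
$G_b(\Q_p)$. Some open subgroup of $\Gamma_x$ has pro-$p$ image. Let $P$ be a
Sylow $\ell$-subgroup of this open subgroup. Then $P$ acts trivially on $N$
and has cohomological dimension $e$, so $H^e(P,\F_\ell)\neq 0$ \cite[I.4.1,
Proposition 21]{Serre}. The hypercohomology spectral sequence and the right
exactness of $H^e(P,-)$ give a surjection
\[H^{e+m}(P,A_x)=H^e(P,N)\longrightarrow H^e(P,\F_\ell)\otimes N/\ell N.\]
The target is nonzero because $N\neq 0$ is killed by $\ell^n$. Hence $m\le
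d-e\le d_b$.
\end{proof}

\section{The Hodge-Tate period map}\label{s.2}
In this section the Shimura datum is arbitrary and no Igusa stack appears. We
fix compactifications in Subsection \ref{ss.comp}. The two parts of Theorem
\ref{t.HT} are proved in Subsections \ref{ss.fin} and \ref{ss.artin}.

\subsection{Compactifications}\label{ss.comp}
Let $(\sG,\sX)$ be a Shimura datum with Hodge cocharacter $\mu$, and put
$G=\sG_{\Q_p}$. Let $E\subseteq C$ be the completion of the reflex field at a
place above $p$. Fix a neat level $K^p$ and an open pro-$p$ subgroup
$K_0\subseteq G(\Q_p)$. For $K\subseteq K_0$ open, let $S_K$ be the adic
space over $C$ attached to $\Sh_{K^pK}(\sG,\sX)$, and put
$S_\infty=\varprojlim S_K$.

Choose a smooth projective toroidal compactification $\bar S_{K_0}$ with
normal crossings boundary, and let $\bar S_K$ be its normalization in $S_K$.
These spaces come from projective schemes over $E$. Put $\bar
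S_\infty=\varprojlim \bar S_K$. At each level, $j$ denotes the inclusion of
the Shimura variety and $\omega$ the pullback of the logarithmic canonical
bundle of $\bar S_{K_0}$. We use two known facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The Hodge-Tate period map $\pi\colon S_\infty\to \Fl$ extends
    to a $K_0$-equivariant map of diamonds $\bar\pi\colon \bar S_\infty\to
    \Fl$. Equivariant bundles on $\Fl$ attached to representations of the
    Levi subgroup pull back to the canonical extensions of the corresponding
    automorphic bundles. In particular, the anticanonical bundle satisfies
    $\bar\pi^*\omega_{\Fl}^{-1}\simeq \omega$. This is a consequence of
    \cite{DLLZ}; see \cite[Theorem 4.4.40]{BP} or \cite[Section 4.2]{RC}.
\item\label{S2} A positive power of $\omega$ is the pullback of an ample line
    bundle on the minimal compactification of $S_{K_0}$ \cite[Proposition
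    3.4]{Mumford}.
\end{enumerate}

The map $\bar\pi$ is proper, so $\pi_!=\bar\pi_*j_!$. Let $V\subseteq \Fl$ be
a quasi-compact open, stable under $K\subseteq K_0$. Then $\bar\pi^{-1}(V)$
is the preimage of a quasi-compact open $\bar V_K\subseteq \bar S_K$. For any
sheaf $F$ of $\Lambda$-modules on $S_K$, we have
\begin{equation}\label{e.level}
R\Gamma(V,\pi_!F)^K\simeq R\Gamma(\bar V_K,j_!F).
\end{equation}
Indeed, $R\Gamma(V,\pi_!F)$ is the colimit of the complexes $R\Gamma(\bar
V_{K'},j_!F)$ for $K'$ open and normal in $K$, and $S_K$ is the quotient of
$S_{K'}$ by the $p$-group $K/K'$.

For the rest of this section, $W$ is an \emph{algebraic local system} on
$S_{K_0}$, that is, the analytification of a locally constant \'etale sheaf of
finite projective $\Lambda$-modules on the scheme $\Sh_{K^pK_0,C}$. Its
monodromy is finite.

\subsection{Finiteness}\label{ss.fin}
Theorem \ref{t.HT} (a) is the case $U=S_{K_0}$ of the following.

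\begin{prop}\label{p.fin}
Let $u\colon U\to S_{K_0}$ be either the identity or the inclusion of a
quasi-compact open. For every quasi-compact open $V\subseteq \Fl$ and every
open $K\subseteq K_0$ stabilizing $V$, the complex
$R\Gamma(V,\pi_!u_!u^*W)^K$ is perfect.
\end{prop}

\begin{proof}
By \eqref{e.level}, the complex is $R\Gamma(\bar V_K,j_!u_!u^*W)$. Its
formation commutes with extension of coefficients, and $W$ is defined over a
finitely generated subring of $\Lambda$. So we may assume $\Lambda$
Noetherian.

By Raynaud's theory, $\bar S_K$ has a flat projective model $\cS$ over
$\cO_C$ such that $\bar V_K=\spe^{-1}(\cV)$ for an open $\cV$ of the special
fiber $\cS_k$. If $U$ is quasi-compact, we arrange that its preimage in $S_K$
is $\spe^{-1}(\cU)$ for an open $\iota\colon \cU\to\cS_k$. Otherwise we let
$\iota$ be the identity of $\cS_k$. Huber's comparison theorem identifies
$\spe_*j_!W$ with the algebraic nearby cycles $\Psi j_!W$, and $\spe_*$
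commutes with extension by zero from open formal subschemes \cite[Theorem
3.5.13, Corollary 3.5.11]{Huber}. Thus
\begin{equation}\label{e.psi}
R\Gamma(\bar V_K,j_!u_!u^*W)\simeq R\Gamma(\cV,\iota_!\iota^*\Psi j_!W).
\end{equation}
The complex $\Psi j_!W$ is constructible of finite tor-dimension
(\cite[Proposition 4.2.5]{Huber}, \cite[Corollary 3.9]{LZ}). Since $\cV$ is
of finite type over $k$, the right-hand side is perfect by Deligne's
finiteness theorem.
\end{proof}

\subsection{Artin vanishing}\label{ss.artin}

\begin{definition}
An open $V\subseteq \Fl$ is \emph{elementary} if there are $m\ge 1$ and
sections $s_0,\dots,s_N$ of $\omega_{\Fl}^{-m}$ without common zero such that
$V=\{|s_i|\le |s_0|\text{ for all }i\}$.
\end{definition}

\begin{lemma}\label{l.basis}
Elementary opens are quasi-compact and form a basis of the topology.
\end{lemma}

\begin{proof}
Quasi-compactness is clear. There is a flat projective model of $\Fl$ over
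$\cO_C$ on which a power of $\omega_{\Fl}^{-1}$ extends to a very ample line
bundle, and every admissible blow-up of it has the same property. Given a
point $x$ of a quasi-compact open $V_1$, we can therefore find such a model
$\mathcal{F}\subseteq \mathbb{P}^r_{\cO_C}$ with $V_1=\spe^{-1}(\cV_1)$ for an
open $\cV_1\subseteq\mathcal{F}_k$. Choose a homogeneous polynomial $s_0$ over
$\cO_C$ of positive degree whose nonvanishing locus on $\mathcal{F}_k$
contains $\spe(x)$ and lies in $\cV_1$. Let $s_1,\dots,s_N$ be the monomials
of the same degree. The resulting elementary open contains $x$ and lies in
$V_1$.
\end{proof}

For data of Hodge type, the next proposition is contained in Scholze's work
\cite{Scholze}, and for abelian type see \cite[Section 4.4]{BP}. The models
in our proof are analogous to those of \cite{Scholze} and of Pilloni and
Stroh \cite{PS}. To contract them in general, we use the following case of a
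theorem of Witaszek \cite{Wit}: a line bundle on a projective scheme over the
ring of integers of a $p$-adic field is semiample if it is semiample on the
generic fiber and modulo~$p$.

\begin{prop}\label{p.aff}
Let $V\subseteq \Fl$ be elementary. For $K$ sufficiently small, there are an
affinoid $V^*$ of dimension at most $d$, a proper map $c\colon \bar V_K\to
V^*$, and a Zariski open $V^\dagger\subseteq V^*$ such that
$c^{-1}(V^\dagger)=\bar V_K\cap S_K$ and $c$ is an isomorphism over
$V^\dagger$.
\end{prop}

\begin{proof}
Let $s_0,\dots,s_N$ define $V$. By \ref{S1}, the $t_i=\bar\pi^*s_i$ are
sections of $\omega^m$ on $\bar S_\infty$ without common zero.

\emph{Step 1: approximation.} We view $\bar S_\infty$ as the limit of the
spaces $\bar S_{K,E'}$, where $E'\subseteq C$ runs through the finite
extensions of $E$, and we call these the finite levels. Let $y\in \bar
S_\infty$, let $y_0$ be its image in $\bar S_{K_0,E}$, and let $t$ be a basis
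of $\omega^m$ near $y_0$. The transition maps are finite, so $y$ is
represented by a point with values in a completed algebraic closure of
$\cH(y_0)$. The value $(t_i/t)(y)$ is invariant under the continuous
automorphisms fixing the residue fields of the images of $y$ at all finite
levels. By the Ax-Sen-Tate theorem, it lies in the closure of the union of
these fields. Hence there are sections $t'_i$ of $\omega^m$, defined near the
image of $y$ at some finite level, such that
\begin{equation}\label{e.approx}
|t_i-t'_i|\le |p|\cdot\max_h |t_h|\qquad (0\le i\le N)
\end{equation}
at $y$. These conditions are open, and $|\bar S_\infty|$ is a quasi-compact
limit of the finite levels. So there are a single finite level $\bar
S_{K,E'}$, a finite cover of it by quasi-compact opens $U_\alpha$, and
sections $t'_i=t_{i\alpha}$ of $\omega^m$ on $U_\alpha$ satisfying
\eqref{e.approx} on the preimage of $U_\alpha$. These data pull back to every
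smaller $K$, and we take $K$ to stabilize $V$.

\emph{Step 2: a model.} Let $U_{i\alpha}\subseteq U_\alpha$ be the
quasi-compact open where $|t_{h\alpha}|\le |t_{i\alpha}|$ for all $h$. Choose
a normal flat projective model $\cS$ of $\bar S_{K,E'}$ over $\cO_{E'}$ such
that each $U_{i\alpha}$ is the tube of an open $\cU_{i\alpha}$ of the special
fiber. By normality, the functions on an open of the formal completion
$\hat\cS$ are the functions bounded by $1$ on its tube. By \eqref{e.approx},
$t_{i\alpha}/t_{h\beta}$ has absolute value $1$ on $U_{i\alpha}\cap
U_{h\beta}$. There is thus a line bundle $\cL$ on $\hat\cS$ with generic
fiber $\omega^m$ and with basis $t_{i\alpha}$ on $\cU_{i\alpha}$. It
algebraizes to $\cS$.

Again by \eqref{e.approx}, for each $i$ the sections $t_{i\alpha}$ glue
modulo $p$ to a section $\bar t_i$ of $\cL/p$. These sections generate
$\cL/p$, and $\bar V_K$ is the tube (over $C$) of $\{\bar t_0\neq 0\}$.

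\emph{Step 3: contraction.} The bundle $\cL$ is globally generated modulo $p$
and semiample on the generic fiber by \ref{S2}. By Witaszek's theorem, it is
semiample. So there is a morphism $c\colon \cS\to \cS^*$ of projective
$\cO_{E'}$-schemes with $c_*\cO=\cO$ and $\cL^r\simeq c^*\mathcal{A}$ for
some $r\ge 1$ and some ample $\mathcal{A}$. On generic fibers, $c$ is the
Stein factorization of the map to the minimal compactification of $S_{K_0}$.
In particular, $S_K$ is the preimage of an open over which $c$ is an
isomorphism.

Let $\cS/p\to Z\to \cS^*/p$ be the Stein factorization of $c$ modulo $p$. The
fibers of $c$ are geometrically connected, so $Z\to \cS^*/p$ is a finite
universal homeomorphism. The section $\bar t_0^{\,r}$ descends to a section
of the ample bundle $\mathcal{A}|_Z$, whose nonvanishing locus is affine. By
Chevalley's theorem, its image $\cV^*$ is an affine open of $\cS^*/p$, and
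$c^{-1}(\cV^*)=\{\bar t_0\neq 0\}$. We take for $V^*$ the tube of $\cV^*$
over $C$.
\end{proof}

We recall the rigid analytic Artin vanishing theorem, due to Hansen
\cite{Hansen} and to Bhatt and Mathew \cite[Section 7]{BM}: if $X$ is an
affinoid over $C$ and $F$ is a Zariski-constructible sheaf of
$\Z/\ell^n\Z$-modules on $X$, then $H^i(X,F)=0$ for $i>\dim X$.

\begin{proof}[Proof of Theorem \ref{t.HT} (b)]
By Lemma \ref{l.basis}, it suffices to treat $V$ elementary. Let $V'\to V$ be
finite \'etale. For $K$ small, Proposition \ref{p.aff} applies and the finite
\'etale cover $\bar S_\infty\times_{\Fl}V'$ of $\bar\pi^{-1}(V)$ descends to
a cover $Y_K\to \bar V_K$. Put $Y_{K'}=Y_K\times_{\bar V_K}\bar V_{K'}$ for
$K'\subseteq K$. Then
\[H^i(V',\pi_!W)=\varinjlim_{K'}H^i(Y_{K'},j_!W).\]
The composite $g\colon Y_{K'}\to \bar V_K\to V^*$ is proper. It is finite
\'etale over $V^\dagger$, and $g^{-1}(V^\dagger)$ is the complement of the
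boundary. Hence $g_*j_!W$ is the extension by zero of a local system on
$V^\dagger$ with finite monodromy. This is a filtered colimit of
Zariski-constructible sheaves of $\Z/\ell^n\Z$-modules on the affinoid $V^*$,
so its cohomology vanishes in degrees $>d$.
\end{proof}

\section{Igusa sheaves}\label{s.3}
We prove parts (a) and (b) of Theorem \ref{t.main} in Subsection
\ref{ss.main}, for any Shimura datum with an Igusa stack. Part (c) is proved
in Subsection \ref{ss.good}. That is the only place where we use integral
models related to moduli of abelian varieties.

\subsection{Local acyclicity and semiperversity}\label{ss.main}
We keep the notation of Section \ref{s.2}, and we list the properties of
Igusa stacks that will be used.

\begin{definition}\label{d.igs}
By an \emph{Igusa stack} we mean a map of v-stacks $f\colon \Igs\to \cB$, for
which $f_!$ is defined, with the following properties.
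\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} There is a $G(\Q_p)$-equivariant isomorphism $S_\infty\simeq
    \Igs\times_{\cB}\Fl$ over $\Fl$, where $G(\Q_p)$ acts trivially on
    $\Igs$.
\item\label{I2} $\Igs$ is $\ell$-cohomologically smooth of dimension $0$ over
    $k$, with constant dualizing complex.
\end{enumerate}
A local system $W$ of finite projective $\Lambda$-modules on $\Igs$ is
\emph{standard} if, for some $K_0$, its pullback to $[S_\infty/K_0]$ comes
from an algebraic local system on $S_{K_0}$ that becomes constant on the
Shimura variety of some smaller level.
\end{definition}

For data of abelian type, such a stack is constructed in \cite{DHKZ2} (see
Sections 1.2 and 5.1 there), and the standard local systems of that paper are
standard in the above sense. The good reduction locus $\Igs^\circ\subseteq
\Igs$ is an open substack. Under \ref{I1}, it corresponds to the
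quasi-compact open $S_K^\circ\subseteq S_K$ defined by Imai and Mieda
\cite{IM}. Parts (a) and (b) of Theorem \ref{t.main} are therefore contained
in the following.

\begin{theorem}\label{t.gen}
Let $f\colon \Igs\to \cB$ be an Igusa stack for an arbitrary Shimura datum
and let $W$ be a standard local system.
\begin{enumerate}
\item Let $f'$ be either $f$ or its restriction to an open substack
    corresponding to a quasi-compact open of $S_{K_0}$. Then $f'_!W$ and
    $f'_*W$ are universally locally acyclic.
\item We have $f_!W\in \pD^{\le 0}$ and $f_*W\in \pD^{\ge 0}$. If the Shimura
    variety is proper, then $f_*W$ is perverse.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u\colon U\to S_{K_0}$ be the open corresponding to $f'$. By \ref{I1} and
base change, $\BL^*f'_!W\simeq \pi_!u_!u^*W$, equivariantly for $K_0$. In
particular, $f'_!W$ is bounded. By Propositions \ref{p.fin} and \ref{p.ula},
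$f'_!W$ is universally locally acyclic. By Theorem \ref{t.HT} (b) and
Proposition \ref{p.perv}, $f_!W\in\pD^{\le 0}$.

The dual $W^\vee$ is standard, and \ref{I2} gives
\begin{equation}\label{e.verdier}
f'_*W\simeq \mathbb{D}(f'_!W^\vee).
\end{equation}
The assertions on $*$-direct images now follow from \ref{B4} and
\eqref{e.dual}. If the Shimura variety is proper, then so is $\pi$. Hence $f$
is proper by \ref{I1}, and $f_!W\simeq f_*W$.
\end{proof}

\begin{cor}
In the situation of Theorem \ref{t.gen}, let $x\in \Fl^b(C)$. Then
$R\Gamma_c(\pi^{-1}(x),W)$ is a complex of smooth representations of
$G_b(\Q_p)$ with perfect invariants under every open pro-$p$ subgroup, and
\[H^i_c(\pi^{-1}(x),W)=0\qquad\text{for }i>\langle 2\rho,\nu_b\rangle.\]
\end{cor}

When integral models are available, the fibers of $\pi$ are closely related
to Igusa varieties, and this bound is usually deduced from their geometry.

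\begin{proof}
By base change, the complex is $(f_!W)_b$. Apply Propositions \ref{p.fin} and
\ref{p.ula}, and Theorem \ref{t.gen} (b).
\end{proof}

The next statement applies in particular to localizations at maximal ideals
of the Hecke algebra away from $p$. It extends the concentration result of
\cite[Section 6.1]{CS1} to all proper Shimura varieties of abelian type and
all $p$.

\begin{cor}
In the situation of Theorem \ref{t.gen}, assume that the Shimura variety is
proper. Let $A$ be a direct summand of $f_*W$, and let $b$ have minimal $d_b$
among the points with $A_b\neq 0$. Then $A_b$ is concentrated in degree
$d_b$.
\end{cor}

\begin{proof}
Every generization $b'\neq b$ of $b$ has $d_{b'}<d_b$, so $A_{b'}=0$. Thus
$i_b^!A\simeq i_b^*A$. Since $A$ is perverse, this complex lies in $D^{\ge
d_b}\cap D^{\le d_b}$.
\end{proof}

\subsection{The good reduction locus}\label{ss.good}
Assume now that $(\sG,\sX)$ is of abelian type. Let $u\colon S_K^\circ\to
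S_K$ be the good reduction locus, and put $W^\partial=W/u_!u^*W$. We start
with Hodge type, where the point is that $\pi$ is constant along the toric
directions of the boundary charts. This property of $\pi$ already appears in
\cite{Scholze}.

\begin{prop}\label{p.hodge}
Let $(\sG,\sX)$ be of Hodge type and let $\Lambda=\Z/\ell^n\Z$. For every
quasi-compact open $V\subseteq \Fl$ and every open $K\subseteq K_0$
stabilizing $V$, we have $R\Gamma(V,\pi_!\Lambda^\partial)^K=0$.
\end{prop}

\begin{proof}
Let $\cS$ be the model of $S_K$ over $\cO_E$ obtained by normalization over a
Siegel moduli scheme, so that $S_K^\circ$ is the tube of its special fiber.
Madapusi Pera constructed a projective toroidal compactification $\bar\cS$
with the following local structure (\cite[Theorem 4.1.5]{MP}; see also
\cite[Proposition 2.2]{LS}). For each boundary stratum $\cZ$, there are a
split torus $T$, a $T$-torsor $\Xi\to \cC$ over a normal $\cO_E$-scheme, and
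a nonzero cone $\sigma\subseteq X_*(T)_{\mathbb{R}}$, such that the
completion of $\bar\cS$ along $\cZ$ is the completion of the torus embedding
$\Xi(\sigma)$ along its closed stratum. On this chart, the universal abelian
variety $\mathcal{A}$ arises by Mumford's construction from a semi-abelian
scheme $\cG$ defined over $\cC$.

The Siegel period map extends to the minimal compactification
\cite{Scholze}, so $\pi$ extends to the present toroidal compactification,
and we may use the latter in \eqref{e.level}. Apply \eqref{e.psi} to a
blow-up $r\colon \cS'\to \bar\cS$, defined over a finite extension of $E$,
with $\bar V_K=\spe^{-1}(\cV)$. We obtain
\[R\Gamma(V,\pi_!\Lambda^\partial)^K\simeq R\Gamma(\cV\cap
r^{-1}(\partial),\Psi j_!\Lambda),\]
where $\partial$ is the boundary of $\bar\cS_k$.

From now on we work with Berkovich spaces. Let $\delta=-\log\max|g|$, where
$g$ runs through local generators of the ideal of the reduced boundary of
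$\bar\cS$. This is a continuous function on the generic fiber with values in
$[0,\infty]$. By \cite[Theorem 3.1, Corollary 3.5]{Ber2}, the cohomology of
$\Psi j_!\Lambda$ on a subscheme of the special fiber is the cohomology of
$j_!\Lambda$ on its tube. Here the tube is $\bar V_K\cap\{\delta>0\}$. It is
exhausted by the interiors of the compact analytic domains $\bar
V_K\cap\{\delta\ge \epsilon\}$, $\epsilon>0$. It therefore suffices to show
that
\[R\Gamma_c(X_\epsilon,\Lambda)=0,\qquad X_\epsilon=S_K\cap \bar
V_K\cap\{\delta\ge \epsilon\}.\]
Compact supports are taken in the sense of \cite[Section 5]{Ber1}, so they
satisfy excision and base change.

The space $X_\epsilon$ is partitioned into finitely many locally closed
analytic domains, according to the boundary stratum $\cZ$ to which a point
specializes. The points of $S_K$ specializing to $\cZ$ form a space over the
generic fiber of the $p$-adic completion of $\cC$. Its geometric fiber, over
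an algebraically closed field $C'$, is
\[F=\val^{-1}(\sigma^\circ)\subseteq T_{C'}^{\mathrm{an}},\]
where $\val\colon T^{\mathrm{an}}_{C'}\to X_*(T)_{\mathbb{R}}$ is the
valuation map and $\sigma^\circ$ is the relative interior of $\sigma$. We are
reduced to showing that the preimage of $X_\epsilon$ in $F$ has no compactly
supported cohomology.

On $F$, the group $\cG$ is constant, and $T_p\cG$ is a constant subsheaf of
$T_p\mathcal{A}$. The Hodge-Tate filtration of $\mathcal{A}$ is the image of
$\mathrm{Lie}\,\cG(1)\subseteq T_p\cG\otimes C'$ \cite[Proposition
III.3.1]{Scholze}. A level structure at $p$ turns the inclusion
$T_p\cG\subseteq T_p\mathcal{A}$ into an embedding $T_p\cG\to \Q_p^{2\dim
\mathcal{A}}$, and this embedding determines the value of $\pi$. Its class
modulo $K$ is a continuous function from the connected space $F$ to a totally
disconnected space, so it is constant. Since $V$ is $K$-stable, $F$ maps
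either into $\bar V_K$ or into its complement.

The preimage of $X_\epsilon$ in $F$ is thus empty or equal to
$F\cap\{\delta\ge\epsilon\}$. The ideal of the boundary is generated by
monomials, so $\delta|_F=\phi\circ\val$ for a function $\phi$ on
$\sigma^\circ$ that is continuous, positive, and homogeneous of degree one.
The map $\val$ is proper, and the cohomology sheaves of $\val_*\Lambda$ are
constant, given by the exterior algebra on the Kummer classes of the
characters of $T$. Finally,
\[\{\phi\ge\epsilon\}\simeq \{\phi=\epsilon\}\times[\epsilon,\infty)\]
has no compactly supported cohomology with constant coefficients. The Leray
spectral sequence for $\val$ gives the required vanishing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main} (c)]
By \eqref{e.verdier}, it suffices to treat $f^\circ_!W\to f_!W$. Its cone
pulls back to $\pi_!W^\partial$ on $\Fl$. By the generation statement in the
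proof of Proposition \ref{p.ula}, it suffices to show that
$R\Gamma(V,\pi_!W^\partial)^K=0$ for each quasi-compact open $V$ and all
sufficiently small $K$.

For such $K$, there is a finite \'etale map from $S_K$ to a Shimura variety
$S'$ for the adjoint datum, of neat level $K'^pK'$, where $K'\subseteq
G^{\mathrm{ad}}(\Q_p)$ is pro-$p$ and stabilizes $V$. Both $\pi$ and the good
reduction locus are pulled back from the adjoint datum. For $Y$ finite
\'etale over $S'$, let $h\colon Y\to [\Fl/K']$ be induced by the period map.
For a local system $L$ on $Y$, define $L^\partial$ using the preimage of
$S'^\circ$, and put
\[B(Y,L)=R\Gamma([V/K'],h_!L^\partial).\]
Since $K$ and $K'$ are pro-$p$, we have
$B(S_K,W)=R\Gamma(V,\pi_!W^\partial)^K$. This complex is the direct sum of
the $B(Y,W)$ over the connected components $Y$ of $S_K$.

The group $\sG(\mathbb{A}_f)$ acts transitively on the connected components
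of the tower. After conjugating the levels and translating $V$, we may
therefore assume that $Y$ is the neutral component. Let $(\sG_1,\sX_1)$ be a
datum of Hodge type with a central isogeny $\sG_1^{\mathrm{der}}\to
\sG^{\mathrm{der}}$ identifying the connected adjoint data. Choose a
sufficiently small level for $\sG_1$ that is normalized by $K'^pK'$, and let
$S_1$ be the corresponding Shimura variety. Its neutral component $Y_1$ is
then a finite Galois cover of $Y$ over $S'$ on which $W$ is constant
\cite[2.1]{Deligne}. Proposition \ref{p.hodge} gives
$B(S_1,\Z/\ell^n\Z)=0$. Passing to a direct summand and tensoring with the
stalk of $W$, we get $B(Y_1,W)=0$. Hence
\[B(Y,W)=R\Gamma(\Gal(Y_1/Y),B(Y_1,W))=0.\qedhere\]
\end{proof}

\begin{thebibliography}{DHKZ26}
\small
\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne,
\emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Ber93]{Ber1} V.~Berkovich, \emph{\'Etale cohomology for
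non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[Ber96]{Ber2} V.~Berkovich, \emph{Vanishing cycles for formal
schemes.~II}, Invent. Math. 125 (1996).

\bibitem[BM21]{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke
Math. J. 170 (2021).

\bibitem[BP21]{BP} G.~Boxer and V.~Pilloni, \emph{Higher Coleman theory},
arXiv:2110.10251.

\bibitem[CHZ26]{CHZ} A.~Caraiani, L.~Hamann, and M.~Zhang,
\emph{Intersection cohomology of Igusa stacks}, arXiv:2607.25889.

\bibitem[CS17]{CS1} A.~Caraiani and P.~Scholze, \emph{On the generic part of
the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186
(2017).

\bibitem[CS24]{CS2} A.~Caraiani and P.~Scholze, \emph{On the generic part of
the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199
(2024).

\bibitem[DHKZ24]{DHKZ1} P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang,
\emph{Igusa stacks and the cohomology of Shimura varieties},
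arXiv:2408.01348.

\bibitem[DHKZ26]{DHKZ2} P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang,
\emph{Igusa stacks and the cohomology of Shimura varieties~II},
arXiv:2603.24921.

\bibitem[Del79]{Deligne} P.~Deligne, \emph{Vari\'et\'es de Shimura:
interpr\'etation modulaire, et techniques de construction de mod\`eles
canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979).

\bibitem[DLLZ23]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu,
\emph{Logarithmic Riemann-Hilbert correspondences for rigid varieties},
J. Amer. Math. Soc. 36 (2023).

\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the
local Langlands correspondence}, arXiv:2102.13459.

\bibitem[HL23]{HL} L.~Hamann and S.~Y.~Lee, \emph{Torsion vanishing for some
Shimura varieties}, arXiv:2309.08705.

\bibitem[Han20]{Hansen} D.~Hansen, \emph{Vanishing and comparison theorems in
rigid analytic geometry}, Compos. Math. 156 (2020).

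\bibitem[Hub96]{Huber} R.~Huber, \emph{\'Etale cohomology of rigid analytic
varieties and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

\bibitem[IM20]{IM} N.~Imai and Y.~Mieda, \emph{Potentially good reduction
loci of Shimura varieties}, Tunis. J. Math. 2 (2020).

\bibitem[Kim25]{Kim} D.~Kim, \emph{On the uniqueness and functoriality of
Igusa stacks}, preprint, 2025.

\bibitem[LS18]{LS} K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic
\'etale sheaves}, Compos. Math. 154 (2018).

\bibitem[LZ22]{LZ} Q.~Lu and W.~Zheng, \emph{Categorical traces and a
relative Lefschetz-Verdier formula}, Forum Math. Sigma 10 (2022).

\bibitem[MP19]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of
integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm.
Sup\'er. 52 (2019).

\bibitem[Mum77]{Mumford} D.~Mumford, \emph{Hirzebruch's proportionality
theorem in the non-compact case}, Invent. Math. 42 (1977).

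\bibitem[Nee92]{Neeman} A.~Neeman, \emph{The connection between the
$K$-theory localization theorem of Thomason, Trobaugh and Yao and the
smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm.
Sup\'er. 25 (1992).

\bibitem[PS16]{PS} V.~Pilloni and B.~Stroh, \emph{Cohomologie coh\'erente et
repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).

\bibitem[RC22]{RC} J.~E.~Rodr\'iguez Camargo, \emph{Locally analytic
completed cohomology}, arXiv:2209.01057.

\bibitem[Sch15]{Scholze} P.~Scholze, \emph{On torsion in the cohomology of
locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Sch17]{ECD} P.~Scholze, \emph{\'Etale cohomology of diamonds},
arXiv:1709.07343.

\bibitem[SW20]{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on
$p$-adic geometry}, Ann. of Math. Stud. 207, Princeton University Press,
2020.

\bibitem[Ser97]{Serre} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

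\bibitem[Wit24]{Wit} J.~Witaszek, \emph{Relative semiampleness in mixed
characteristic}, Duke Math. J. 173 (2024).

\bibitem[YZ25]{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the
cohomology of Shimura varieties of abelian type}, preprint, 2025.

\bibitem[Zha23]{Zhang} M.~Zhang, \emph{A PEL-type Igusa stack and the
$p$-adic geometry of Shimura varieties}, arXiv:2309.05152.
\end{thebibliography}
\end{document}
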